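\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\dep}{depth}

\title{A topological Birch theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{52A35 (primary), 05C65, 05C70 (secondary)}
\keywords{Topological Tverberg problem, perfect matchings, blow-ups}

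\begin{document}

\begin{abstract}
Birch proved in 1959 that any $3r$ points in the plane can be split into $r$
triangles with a common point. The continuous analogue in dimension $d$ says
that every continuous map from the simplex with $(d+1)r$ vertices to $\R^d$
sends $r$ disjoint faces to sets with a common point. This bound was
conjectured by Blagojevi\'c, Frick and Ziegler, and equivariant methods have
confirmed it for a set of integers $r$ of density zero. We prove it for every
$d$ and all sufficiently large $r$. Moreover, the faces can be chosen to avoid
any given family of small maximum degree.

The proof uses no group actions. We view the partition as a perfect matching,
adapt the blow-up method of Lang and Sanhueza-Matamala to a family of
hypergraphs indexed by $\R^d$, and locate the common point with the Lov\'asz
Local Lemma.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

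By a theorem of Birch~\cite{Bir}, any $3r$ points in the plane can be divided
into $r$ triples whose convex hulls share a point. Tverberg~\cite{Tve}
extended this to $\R^d$ and showed that $(d+1)r-d$ points suffice if smaller
parts are allowed. Both results are statements about affine maps from a
simplex to $\R^d$, and B\'ar\'any asked in 1976 what remains of them for
continuous maps. The answer depends on the arithmetic of~$r$. Tverberg's
theorem survives when $r$ is a prime power~\cite{BSS,Oza,Vol}, and for every
other $r$ it fails in high dimensions~\cite{BFZ,Fri,MW}.

The counterexamples do not affect Birch's form of the statement, which has
$d+1$ vertices for each part. That form is expected to hold for continuous maps
regardless of the prime factors of $r$ (Conjecture~\ref{con:birch}). Our main
result proves it, in each dimension, for all but finitely many~$r$. We write
$\Delta_N$ for the simplex with $N+1$ vertices.

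\begin{theorem}[Topological Birch Theorem]\label{thm:simple}
For every $d\geq1$, there is $r_0$ such that the following holds for all
$r\geq r_0$. For every continuous map $f\colon\Delta_{(d+1)r-1}\to\R^d$, there
are pairwise disjoint $d$-dimensional faces $\sigma_1,\dots,\sigma_r$ with
\[ f(\sigma_1)\cap\dots\cap f(\sigma_r)\neq\varnothing. \]
\end{theorem}

Sections~\ref{sec:background} and~\ref{sec:framework} put this into context.
The outcomes of the paper are as follows.
\begin{itemize}
\item For large $r$, the topological Tverberg conjecture is off by at most one
part, and by at most $d$ vertices (Corollary~\ref{cor:tverberg}). Rounding $r$
up to a prime power gives an error of $O(dr^{0.525})$ vertices.
\item Theorem~\ref{thm:simple} follows from a stronger statement about winding
numbers, in which a sparse family of faces may be forbidden
(Theorem~\ref{thm:general}).
\item The topological part of the proof is a coloured variant of Gromov's
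overlap theorem (Proposition~\ref{pro:selection}), which has a short
probabilistic proof.
\end{itemize}
We do not settle Conjecture~\ref{con:birch} for small $r$, and we do not decide
whether the last $d$ vertices can be saved.

\subsection*{Organisation of the paper}
Section~\ref{sec:background} reviews earlier work and lists applications. In
Section~\ref{sec:framework}, we state the general theorem and describe the
method. The applications are derived in Section~\ref{sec:applications}.
Section~\ref{sec:main} proves the general theorem from three propositions on
decomposition, allocation and selection. These are established in
Sections~\ref{sec:chains}, \ref{sec:allocation} and~\ref{sec:selection}. We
close with open problems in Section~\ref{sec:conclusion}.

\section{Background and applications}\label{sec:background}

Let $N_r(d)$ be the least $N$ such that every continuous map $\Delta_N\to\R^d$
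sends $r$ pairwise disjoint faces to sets with a common point. Generic affine
maps show that $N_r(d)\geq(d+1)(r-1)$. The \emph{topological Tverberg
conjecture} asserted that equality holds.

\subsection*{Prime powers}
Equality is easy for $d=1$. It was proved for primes $r$ by B\'ar\'any,
Shlosman and Sz\H{u}cs~\cite{BSS}, and for prime powers by
\"Ozaydin~\cite{Oza} and Volovikov~\cite{Vol}. These proofs rule out an
equivariant map from a configuration space to a sphere. Sch\"oneborn and
Ziegler~\cite{SZ} reformulated the conjecture in terms of winding numbers.

\subsection*{Beyond prime powers}
If $r$ is not a prime power, then the equivariant map in question
exists~\cite{Oza}. Together with the work of Mabillard and Wagner~\cite{MW} and
a reduction due to Gromov~\cite{Gro} and to Blagojevi\'c, Frick and Ziegler,
this led to counterexamples~\cite{BFZ,Fri}. They exist whenever
$d\geq2r+1$~\cite{AMSW}, and stronger lower bounds for large $d$ were found by
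Avvakumov, Karasev and Skopenkov~\cite{AKS}.

Blagojevi\'c, Frick and Ziegler~\cite[Conjecture~5.5]{BFZ} proposed that
$N_r(d)$ equals $(d+1)(r-1)$ if $r$ is a prime power or $d\leq r$, and
$(d+1)r-1$ otherwise. The upper bound common to both cases was singled out by
Frick and Sober\'on~\cite{FS} as the continuous version of Birch's theorem.

\begin{conjecture}[\cite{BFZ,FS}]\label{con:birch}
We have $N_r(d)\leq(d+1)r-1$ for all $d\geq1$ and $r\geq2$.
\end{conjecture}

Frick and Sober\'on announced a proof in 2020, but the current version of
their manuscript carries an erratum stating that it is incomplete. A separate
argument in~\cite[\S3]{FS} covers the cases where $r$ or $r+1$ is a prime
power, or $2r+1$ is a prime. For general $r$, the bound in the literature is
$N_r(d)\leq(q-1)d+r-1$, where $q\geq r$ is a prime power~\cite[\S5]{BFZ}; see
also the recent discussion in~\cite{Sob1}. With the estimate of Baker, Harman
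and Pintz~\cite{BHP} on gaps between primes, this gives
$N_r(d)\leq(d+1)r+O(dr^{0.525})$.

\subsection*{Applications}
Theorem~\ref{thm:simple} confirms Conjecture~\ref{con:birch} for large $r$.

\begin{corollary}\label{cor:tverberg}
For every $d$ and all sufficiently large $r$, we have
$(d+1)(r-1)\leq N_r(d)\leq(d+1)r-1$. Moreover, every continuous map
$\Delta_{(d+1)(r-1)}\to\R^d$ sends $r-1$ pairwise disjoint faces to sets with a
common point.
\end{corollary}

In the plane, we can control the parity of the winding numbers.

\begin{corollary}\label{cor:drawing}
For all sufficiently large $r$ and every continuous map $K_{3r}\to\R^2$, there
are a point $x$ and $r$ vertex-disjoint triangles, each of which passes through
$x$ or winds around $x$ an odd number of times.
\end{corollary}

One may also ask that certain pairs of vertices lie in different parts. For
affine maps and arbitrary $r$, M.~Blagojevi\'c and P.~Blagojevi\'c~\cite{BB}
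recently obtained such results with the optimal number of vertices. Their
degree bounds depend on the largest prime power dividing $r$. With $d$ more
vertices, we can allow continuous maps and any graph of small linear degree.

\begin{corollary}\label{cor:graph}
For every $d$, there is $\mu>0$ such that the following holds for all
sufficiently large $r$. Let $R$ be a graph on the vertices of
$\Delta_{(d+1)r-1}$ with maximum degree at most $\mu r$. Then the faces in
Theorem~\ref{thm:simple} can be chosen to be independent in $R$.
\end{corollary}

\section{A framework for perfect matchings}\label{sec:framework}

Throughout, $k=d+1$ and $V$ is a set of $n$ vertices. Let $\Delta$ be the
simplex on $V$, whose faces we identify with subsets of $V$. A \emph{$k$-graph}
is a family of $k$-subsets of $V$, called \emph{edges}. A \emph{perfect
matching} is a partition of $V$ into edges.

\subsection{Surrounding graphs}
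Let $f\colon\Delta\to\R^d$ be continuous, and let $\sigma$ be a $k$-set. For
$x\notin f(\partial\sigma)$, the \emph{winding number} of $\sigma$ around $x$
is the class of $f|_{\partial\sigma}$ in
$\widetilde H_{d-1}(\R^d\sm\{x\};\Z_2)=\Z_2$.

\begin{definition}[Surrounding graph]
A $k$-set $\sigma$ \emph{surrounds} $x\in\R^d$ if $x\in f(\partial\sigma)$ or
the winding number of $\sigma$ around $x$ is $1$. We denote by $H_x$ the
$k$-graph of all $k$-sets that surround $x$.
\end{definition}

If $\sigma$ surrounds $x$, then $x\in f(\sigma)$, since otherwise
$f|_{\partial\sigma}$ is null-homotopic in $\R^d\sm\{x\}$.

\begin{theorem}[General Topological Birch Theorem]\label{thm:general}
For every $d\geq1$, there are $\mu>0$ and $n_0$ such that the following holds
for all $n\geq n_0$ divisible by $k$. Let $f\colon\Delta\to\R^d$ be continuous,
and let $F$ be a $k$-graph in which every vertex lies in at most $\mu n^d$
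edges. Then $H_x\sm F$ has a perfect matching for some $x\in\R^d$.
\end{theorem}

\subsection{Connectivity and space}
We measure connectivity by chains of complete blow-ups. An \emph{ordered edge}
of a $k$-graph $G$ is a tuple $z=(z_1,\dots,z_k)$ whose entries form an edge.
The \emph{box graph} $B(G)$ has the ordered edges as its nodes. Two nodes
$z,z'$ are adjacent if they are disjoint and all $2^k$ tuples in
$\{z_1,z_1'\}\times\dots\times\{z_k,z_k'\}$ are ordered edges of $G$. For a set
$Z$ of ordered edges, $\overline Z$ is the set of edges with an ordering in~$Z$.

\begin{definition}[Linked set]
A non-empty set $Z$ of ordered edges is \emph{$t$-linked} in $G$ if for all
$z,z'\in Z$, possibly equal, there is $1\leq\ell\leq t$ such that $B(G)[Z]$
contains at least $n^{k(\ell-1)}/t$ walks of length $\ell$ from $z$ to $z'$.
\end{definition}

Taking $z=z'$ shows that every node of a $t$-linked set $Z$ has at least
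$n^k/t$ neighbours in $Z$.

\begin{definition}[Framework]
A \emph{$t$-framework} in a $k$-graph $H$ is a pair $(Z,w)$, where
$w\colon H\to[0,1]$ and
\begin{enumerate}[(F1)]
\item $Z$ is $t$-linked in $H$, \hfill(connectivity)
\item $w(\sigma)=1$ for all $\sigma\in\overline Z$, and \hfill(reserve)
\item if $w(\sigma)>0$, then some ordering of $\sigma$ has at least $n^k/t$
neighbours in $Z$. \hfill(proximity)
\end{enumerate}
Its \emph{demand} is the function
$b_w(v)=1-\frac1{2n^d}\sum_{\sigma\ni v}w(\sigma)$, which takes values in
$[1/2,1]$.
\end{definition}

So $b_w$ is what remains to be covered after the fractional matching $w/(2n^d)$
has been set aside. A lack of space is witnessed as follows. For
$u\colon V\to\R$, write $u(\sigma)=\sum_{v\in\sigma}u(v)$ and
$\langle b,u\rangle=\sum_{v\in V}b(v)u(v)$.

\begin{definition}[Barrier]
An \emph{$\eps$-barrier} for a framework $(Z,w)$ in $H$ is a function
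$u\colon V\to\R$ such that
\begin{enumerate}[(B1)]
\item $\langle b_w,u\rangle<0$, and
\item for every $v\in V$, at most $\eps n^k$ edges $\sigma\in\overline Z$
contain a vertex $v'$ with $\sigma-v'+v\in H$ and $u(\sigma-v'+v)<0$.
\end{enumerate}
\end{definition}

It is essential that (B1) has no error term and that (B2) holds for every
vertex.

\subsection{Methodology}
Our starting point is the work of Lang and Sanhueza-Matamala~\cite{LS}, which
builds on that of Lang~\cite{Lan}. They find spanning structures in a
hypergraph that robustly has a connected piece with a perfect fractional
matching, by passing to interlocked complete blow-ups of small hypergraphs.
Inside a blow-up, connectivity lets one move single vertices between clusters,
and an exceptional vertex is treated as a cluster of size one. This removes the
divisibility obstacles described by Keevash and Mycroft~\cite{KM}. We use the
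same mechanism to show that a framework yields a perfect matching or a barrier.
Unlike~\cite{LS}, we cover only the last few vertices with blow-ups. They are
reserved as in the Absorption Method~\cite{RRS} (see also~\cite{Han,LM}), and
the other vertices are matched using regularity, as in Haxell and
R\"odl~\cite{HR}.

Here there is no degree condition, and no single host hypergraph. So we suppose
that no $H_x$ has a perfect matching, cut each $H_x$ into linked pieces, and
obtain a barrier for each piece. We then interpolate the barriers as $x$ moves,
in the spirit of Shapley's KKMS theorem~\cite{Sha}. This preserves (B1) only if
the demand is continuous in $x$. The weights $w$ serve this purpose: they let a
piece enter or leave a framework one layer at a time.

Each barrier gives a set of at least $n/(4d+1)$ vertices that spans almost no
edge of its piece. Finally, we show that such sets cannot be chosen
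consistently over all of $\R^d$. This step is related to Gromov's overlap
theorem~\cite{Gro} and Karasev's topological central point theorem~\cite{Kar}.
The view of $H_x$ as a slowly changing cocycle is due to Gromov.

\subsection{Notation}
We write $\alpha\gg\beta$ if $\beta>0$ is sufficiently small in terms of
$\alpha$ and all constants further to the left. Distances in $\R^d$ are taken
in the maximum norm $|\cdot|$. For a tuple $z$, we obtain $z[i\to v]$ by
replacing its $i$th entry with $v$. For $T\subseteq V$, the $k$-graph $H-T$
consists of the edges of $H$ that avoid $T$.

\section{Proofs of the applications}\label{sec:applications}

Theorem~\ref{thm:simple} follows from Theorem~\ref{thm:general} with $n=kr$ and
$F=\varnothing$, since $x\in f(\sigma)$ for all $\sigma\in H_x$.

\begin{proof}[Proof of Corollary~\ref{cor:tverberg}]
The upper bound is Theorem~\ref{thm:simple}, and the lower bound was noted in
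Section~\ref{sec:background}. For the last statement, delete one vertex and
apply Theorem~\ref{thm:simple} with $r-1$ in place of $r$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:drawing}]
Extend the map continuously to $\Delta_{3r-1}$, and apply
Theorem~\ref{thm:general} with $F=\varnothing$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:graph}]
Let $\mu$ be as in Theorem~\ref{thm:general}, and let $F$ consist of the
$k$-sets that contain an edge of $R$. Each vertex lies in at most
$2\mu rn^{d-1}\leq\mu n^d$ of them, so the theorem applies.
\end{proof}

\section{Main steps of the proof}\label{sec:main}

\subsection{Tame maps}
We begin with the basic properties of surrounding graphs.

\begin{observation}
Let $f\colon\Delta\to\R^d$ be continuous and $x\in\R^d$.
\begin{enumerate}[\upshape(H1)]
\item We have $H_y\subseteq H_x$ for all $y$ sufficiently close to $x$.
\item If a $(k+1)$-set $S$ has no $d$-subset whose image contains $x$, then $S$
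contains an even number of edges of $H_x$.
\item For all $\sigma\in H_x$ and $v\in V$, there is $v'\in\sigma$ with
$\sigma-v'+v\in H_x$.
\end{enumerate}
\end{observation}

\begin{proof}
The winding number of $\sigma$ is locally constant outside the closed set
$f(\partial\sigma)$, which gives (H1). The boundaries of the $k$-subsets of $S$
sum to zero modulo $2$, which gives (H2). In (H3), take $v'=v$ if
$v\in\sigma$. Otherwise we need a second edge in $S=\sigma+v$. If
$x\in f(\rho)$ for a $d$-set $\rho\subseteq S$, then both $k$-subsets of $S$
containing $\rho$ are edges. If not, then (H2) applies.
\end{proof}

Call $f$ \emph{tame} if for every $x\in\R^d$ there is a set $T_x$ of at most
$d^2$ vertices that meets every $d$-set whose image has a point within
distance~$3$ of $x$. In this case,
\begin{equation}\label{eq:tame}
H_y-T_x=H_x-T_x\qquad\text{whenever }|x-y|\leq3.
\end{equation}

\begin{lemma}\label{lem:tame}
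It suffices to prove Theorem~\ref{thm:general} for tame maps.
\end{lemma}

\begin{proof}
Call $f$ \emph{generic} if it is affine on the simplices of a subdivision of
$\Delta$, and the coordinates of the images of the vertices of the subdivision
are algebraically independent. Then $d+1$ pairwise disjoint $(d-1)$-simplices
of the subdivision span $d+1$ hyperplanes without a common point. Hence, for
each $x$, a maximal family of disjoint $d$-sets with $x$ in their image has at
most $d$ members. Its union has at most $d^2$ vertices and meets every $d$-set
whose image intersects a small neighbourhood of $x$. These neighbourhoods cover
the compact set $f(\Delta)$. By Lebesgue's number lemma, a large multiple of
$f$ is tame. So the theorem for tame maps implies the theorem for generic maps.

An arbitrary $f$ is a uniform limit of generic maps $f_i$. For each $f_i$, we
obtain a point $x_i$ and a perfect matching. Along a subsequence, the matching
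is constant and $x_i$ converges to some $x$. A set that does not surround $x$
under $f$ does not surround $x_i$ under $f_i$ for large $i$. So the matching
lies in $H_x\sm F$.
\end{proof}

\subsection{Decomposition}
Every $k$-graph splits into linked pieces that hardly touch each other.

\begin{proposition}[Decomposition]\label{pro:decomposition}
Let $1/k,\eta\gg1/t\gg1/n$. For every $k$-graph $G$, there is a colouring
$\chi\colon\binom Vk\to\{0,\dots,t\}$ such that
\begin{enumerate}[\upshape(D1)]
\item all non-edges and at most $\eta n^k$ edges have colour $0$,
\item at most $\eta n^{k+1}$ sets of size $k+1$ contain two edges of different
colours, and
\item for each colour $a\neq0$ in use, there is a $t$-linked set $Z_a$ in $G$
with $\chi^{-1}(a)\subseteq\overline{Z_a}$.
\end{enumerate}
\end{proposition}

We enlarge pieces as follows. For a set $X$ of nodes of $B(G)$ and
$0<\theta<1$, let $\Gamma_{G,\theta}(X)$ consist of $X$ and all nodes of $B(G)$
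with at least $\theta n^k$ neighbours in $X$. We write $\Gamma^p_{G,\theta}$
for the $p$th iterate.

\begin{lemma}[Growth]\label{lem:growth}
Let $1/t,\beta,\theta\gg1/t'$, and let $G$ be a $k$-graph.
\begin{enumerate}[\upshape(a)]
\item If $Z$ is $t$-linked in $G$, $X\subseteq Z$ has size at least $\beta n^k$
and $\theta<\beta/t^3$, then $Z\subseteq\Gamma^t_{G,\theta}(X)$.
\item For $j$ in some index set, let $Z_j$ be $t$-linked in $G_j\subseteq G$,
and let $0\leq p_j\leq t$. If $|\bigcap_jZ_j|\geq\beta n^k$, then
$\bigcup_j\Gamma^{p_j}_{G_j,\theta}(Z_j)$ is $t'$-linked in $G$.
\end{enumerate}
\end{lemma}

Both results are proved in Section~\ref{sec:chains}.

\subsection{Allocation}
The next result is proved in Section~\ref{sec:allocation}.

\begin{proposition}[Matching or barrier]\label{pro:allocation}
Let $1/k,1/t,\eps\gg1/n$ with $n$ divisible by $k$. Let $H$ be a $k$-graph
without a perfect matching. Then every $t$-framework in $H$ has an
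$\eps$-barrier.
\end{proposition}

\subsection{Selection}
A \emph{grid triangulation} of an axis-parallel cube is obtained by dividing it
into congruent cubes of side at most $1$, and splitting each of these into $d!$
simplices according to the order of the coordinates. We call its vertices
\emph{sites}. The following is proved in Section~\ref{sec:selection}. Its
constants do not depend on how fine the triangulation is.

\begin{proposition}[Selection]\label{pro:selection}
Let $1/d\gg\eta$ and $\eta,1/q\gg1/n$. Let $f$ be tame, and let $\cT$ be a grid
triangulation of a cube $Q$ with $f(\Delta)$ in its interior. For each site
$y$, let $\chi_y$ be a colouring of $\binom Vk$ with at most $q$ colours. For
each colour $a$ of $\chi_y$, let $A(y,a)$ be a set of at least $n/(4d+1)$
vertices. Then $\cT$ has a $d$-simplex $y_0\dots y_d$ for which at least one of
the following holds.
\begin{enumerate}[\upshape(S1)]
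\item More than $\eta n^{k+1}$ sets of size $k+1$ contain two edges of
$H_{y_0}$ that are distinguished by some $\chi_{y_i}$.
\item More than $\eta n^k$ edges $\sigma\in H_{y_0}$ satisfy
$\sigma\subseteq\bigcup_{i=0}^dA(y_i,\chi_{y_i}(\sigma))$.
\end{enumerate}
\end{proposition}

\subsection{Putting everything together}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Choose constants with
\[ 1/d\gg\eta\gg\eta'\gg1/t\gg\mu\gg\theta\gg1/t'\gg1/n. \]
By Lemma~\ref{lem:tame}, we may assume that $f$ is tame. Write $H'_x=H_x\sm F$,
and suppose that no $H'_x$ has a perfect matching. Fix a cube $Q$ with
$f(\Delta)$ in its interior.

\medskip\noindent\emph{Step 1: Local colourings.}
For $j\in\Z^d$, set
\[ G_j=H'_j-T_j\qquad\text{and}\qquad
G_j^+=\bigcap_{x\colon|x-j|\leq1}H'_x. \]
By~\eqref{eq:tame}, we have $G_j\subseteq G_i^+$ whenever $|i-j|\leq2$. Apply
Proposition~\ref{pro:decomposition} to $G_j$, with $\eta'$ in place of $\eta$,
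to obtain a colouring $\chi_j$ and $t$-linked sets $Z_{j,a}$. Let
$\dep_{j,a}(\sigma)$ be the least $p\geq0$ such that $\sigma$ has an ordering
in $\Gamma^p_{G_j^+,\theta}(Z_{j,a})$, or $\infty$ if there is none.

For a finite non-empty $I\subseteq\Z^d$, write
$\chi_I(\sigma)=(\chi_j(\sigma))_{j\in I}$. For $c\in\{0,\dots,t\}^I$, let
$P(c)=\chi_I^{-1}(c)$. We call $c$ \emph{large} if it has no zero entry and
$|P(c)|\geq\mu n^k$. Restrictions of large vectors are large. For $x\in\R^d$,
let
\[ I(x)=\{j\in\Z^d\colon|x-j|\leq1\}\qquad\text{and}\qquad
J(x)=\{j\in\Z^d\colon|x-j|<2\}. \]

\medskip\noindent\emph{Step 2: Frameworks with continuous demand.}
Write $[s]_0^1=\max\{0,\min\{1,s\}\}$ and $\lambda_j(x)=[\,2-2|x-j|\,]_0^1$.
For $x\in Q$ and a large vector $c$ on $I(x)$, define
\begin{equation}\label{eq:weight}
w_{x,c}(\sigma)=\max_{j\in I(x)}
\big[(t+1)\lambda_j(x)-\dep_{j,c_j}(\sigma)\big]_0^1.
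\end{equation}
This function is supported on $H'_x$, since $G_j^+\subseteq H'_x$ for
$j\in I(x)$. Let $b_{x,c}$ be its demand.

\begin{claim}\label{cla:framework}
There is a set $Z$ with $P(c)\subseteq\overline Z$ such that $(Z,w_{x,c})$ is a
$t'$-framework in $H'_x$.
\end{claim}

\begin{proof}[Proof of the claim]
Write $Z_j=Z_{j,c_j}$ for $j\in I(x)$. Permuting the $k$ coordinates is an
automorphism of every box graph. So we may permute the coordinates of each
$Z_j$ without affecting linkedness or depths. Every edge of $P(c)$ has an
ordering in each $Z_j$, and $|I(x)|\leq3^d$. By the pigeonhole principle, we
may therefore assume that $X=\bigcap_jZ_j$ has size at least $\beta n^k$, where
$\beta=\mu/(k!)^{3^d}$. Set
\[ p_j=\max\{0,\lfloor(t+1)\lambda_j(x)\rfloor-1\}\qquad\text{and}\qquad
Z=\bigcup_{j\in I(x)}\Gamma^{p_j}_{G_j^+,\theta}(Z_j). \]
Then $P(c)\subseteq\overline Z$, and (F1) holds by Lemma~\ref{lem:growth}(b).

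For (F2), note that if $(t+1)\lambda_j(x)\geq1$, then the $j$th term
of~\eqref{eq:weight} equals $1$ on all edges of depth at most $p_j$. This
applies to a point $i\in\Z^d$ nearest to $x$, for which $\lambda_i(x)=1$ and
$p_i=t$. If $(t+1)\lambda_j(x)<1$, then $j$ contributes only $Z_j$ to $Z$. As
$Z_j$ is $t$-linked in $G_j\subseteq G_i^+$ and $X\subseteq Z_i$,
Lemma~\ref{lem:growth}(a) gives $Z_j\subseteq\Gamma^t_{G_i^+,\theta}(Z_i)$. So
these edges have weight $1$ as well.

For (F3), suppose that $w_{x,c}(\sigma)>0$. Then
$\dep_{j,c_j}(\sigma)\leq p_j+1$ for some $j$. So an ordering of $\sigma$ lies
in $Z$ or has at least $\theta n^k$ neighbours in $Z$. In both cases, it has at
least $n^k/t'$ neighbours in $Z$.
\end{proof}

By Proposition~\ref{pro:allocation}, this framework has a $\mu$-barrier
$u_{x,c}$.

\medskip\noindent\emph{Step 3: Interpolating the barriers.}
For $y$ close to $x$, we have $I(y)\subseteq I(x)$. Moreover, the maximum
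defining $w_{y,c|I(y)}$ may be taken over $I(x)$, because the additional terms
vanish. So $b_{y,c|I(y)}$ tends to $b_{x,c}$ as $y$ tends to $x$. By (H1) and
(B1), each $x\in Q$ thus has an open neighbourhood $O_x$ in $Q$ such that all
$y\in O_x$ satisfy $|x-y|<1$, $I(y)\subseteq I(x)$, $H_y\subseteq H_x$ and
\begin{equation}\label{eq:near}
\langle b_{y,c|I(y)},u_{x,c}\rangle<0\qquad
\text{for every large $c$ on $I(x)$.}
\end{equation}
The barycentric coordinates of a fine triangulation of $Q$ give a finite
partition of unity $(\psi_\alpha)$ such that each $\psi_\alpha$ is supported in
some $O_{x_\alpha}$, and at most $k$ of these functions are positive at any
point. For a $k$-set $\sigma$ and $y\in Q$, define
\[ U_{\sigma,y}=\sum_\alpha\psi_\alpha(y)\,
u_{x_\alpha,\chi_{I(x_\alpha)}(\sigma)}, \]
where $u_{x,c}=0$ if $c$ is not large. This function on $V$ depends
continuously on $y$. If $\psi_\alpha(y)>0$, then
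$I(y)\subseteq I(x_\alpha)\subseteq J(y)$. So $U_{\sigma,y}$ depends on
$\sigma$ only through $\chi_{J(y)}(\sigma)$.

Let $K_\sigma$ be the set of $y\in Q$ for which $\chi_{J(y)}(\sigma)$ is large.
It is compact, since $J(y')\supseteq J(y)$ for $y'$ close to $y$. For
$y\in K_\sigma$, averaging~\eqref{eq:near} gives
$\langle b,U_{\sigma,y}\rangle<0$, where $b=b_{y,\chi_{I(y)}(\sigma)}$. In
particular, $U_{\sigma,y}$ has a negative value. Let $\widehat U_{\sigma,y}$ be
its positive multiple with minimum $-1$, and set
\[ A(y,\chi_{J(y)}(\sigma))=
\{v\in V\colon\widehat U_{\sigma,y}(v)<1/(2d)\}. \]
As $b$ takes values in $[1/2,1]$, this set $A$ satisfies
\[ 0>\langle b,\widehat U_{\sigma,y}\rangle\geq\frac{n-|A|}{4d}-|A|, \]
and hence $|A|\geq n/(4d+1)$. For vectors $c$ on $J(y)$ that are not large, set
$A(y,c)=V$.

The map $y\mapsto\widehat U_{\sigma,y}$ is uniformly continuous on $K_\sigma$.
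So there is a grid triangulation $\cT$ of $Q$ such that
\begin{equation}\label{eq:uniform}
|\widehat U_{\sigma,y}(v)-\widehat U_{\sigma,y'}(v)|<1/(2d)
\end{equation}
for all $\sigma$, all $v$ and all adjacent sites $y,y'\in K_\sigma$.

\medskip\noindent\emph{Step 4: The contradiction.}
Apply Proposition~\ref{pro:selection} with $q=(t+1)^{4^d}$ and the colouring
$\chi_{J(y)}$ at each site $y$. We obtain a simplex $y_0\dots y_d$. Let
$J=\bigcup_iJ(y_i)$. Every $j\in J$ satisfies $|j-y_0|<3$. So $|J|\leq6^d$, and
by~\eqref{eq:tame} every edge of $H_{y_0}\sm G_j$ meets $T_j$ or lies in $F$.
By (D2), the number of sets counted in (S1) is at most
\[ 6^d(d^2/n+\mu+\eta')n^{k+1}\leq\eta n^{k+1}. \]
So (S1) fails. We show that (S2) fails too. By (D1), the number of
$\sigma\in H_{y_0}$ for which $\chi_J(\sigma)$ is not large is at most
\[ 6^d(d^2/n+\mu+\eta')n^k+t^{6^d}\mu n^k\leq\eta n^k/2. \]

Now fix a large vector $c$ on $J$. All $\sigma\in P(c)$ lie in $H_{y_0}$,
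satisfy $y_0,\dots,y_d\in K_\sigma$, and give the same function
$\widehat U=\widehat U_{\sigma,y_0}$. Pick $v$ with $\widehat U(v)=-1$. By
(H3), we can choose for each $\sigma\in P(c)$ an edge
$\sigma'=\sigma-v'+v\in H_{y_0}$. Since $v\in\sigma'$, we have $\sigma'\in F$
for at most $\mu n^k$ edges $\sigma$. For the others, $\sigma'\in H'_{x_\alpha}$
whenever $\psi_\alpha(y_0)>0$. We apply (B2) to these at most $k$ barriers. It
follows that $\widehat U(\sigma')\geq0$ for all but $(k+1)\mu n^k$ edges
$\sigma\in P(c)$.

If $\widehat U(\sigma')\geq0$, then one of the $d$ vertices of $\sigma-v'$ has
value at least $1/d$ under $\widehat U$. By~\eqref{eq:uniform}, this vertex
lies in none of the sets $A(y_i,\chi_{J(y_i)}(\sigma))$, so $\sigma$ is not
counted in (S2). Summing over $c$, we find that (S2) counts at most
$\eta n^k/2+t^{6^d}(k+1)\mu n^k\leq\eta n^k$ edges. This is a contradiction.
\end{proof}

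\section{Chains of blow-ups}\label{sec:chains}

In this section, we prove Lemma~\ref{lem:growth} and
Proposition~\ref{pro:decomposition}.

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
Suppose that $Z$ is $t$-linked and $X\subseteq Z$ has size at least
$\beta n^k$. By the pigeonhole principle, for each $z\in Z$ there is
$1\leq\ell\leq t$ such that
\begin{equation}\label{eq:walks}
\text{at least $\beta n^{k\ell}/t^2$ walks of length $\ell$ in $Z$ lead from
$z$ to $X$.}
\end{equation}

For (a), we claim that a node outside $\Gamma^\ell_{G,\theta}(X)$ starts at
most $\ell\theta n^{k\ell}$ walks of length $\ell$ that end in $X$. This is
clear for $\ell=0$. For $\ell\geq1$, such a node has fewer than $\theta n^k$
neighbours in $\Gamma^{\ell-1}_{G,\theta}(X)$, and each accounts for at most
$n^{k(\ell-1)}$ walks. By induction, every other neighbour accounts for at most
$(\ell-1)\theta n^{k(\ell-1)}$ walks. This proves the claim. Since
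$t\theta<\beta/t^2$, part (a) follows from~\eqref{eq:walks}.

For (b), let $Y$ be the union in question and $X=\bigcap_jZ_j$. Let $W_\ell(z)$
be the number of walks of length $\ell$ in $B(G)[Y]$ from $z$ to $X$, divided
by $n^{k\ell}$. By~\eqref{eq:walks} and induction on $p\leq p_j$, we have
\[ \sum_{\ell=1}^{t+p}W_\ell(z)\geq\theta^p\beta/t^2\qquad
\text{for all }z\in\Gamma^p_{G_j,\theta}(Z_j). \]
So for $z,z'\in Y$, there are $\ell,\ell'\leq2t$ with
$W_\ell(z),W_{\ell'}(z')\geq\kappa$, where $\kappa=\theta^t\beta/(2t^3)$. The
ends of any two of these walks lie in a common $t$-linked set $Z_j$. We join
them there, and pass to the most frequent joining length $\ell''\leq t$. This
gives at least $(\kappa/t)^2n^{k(\ell+\ell'+\ell''-1)}$ walks of length
$\ell+\ell'+\ell''\leq5t$ from $z$ to $z'$.
\end{proof}

An \emph{$m$-blow-up} in $Y\subseteq V^s$ is an array
$(v_{i,a})_{i\in[s],a\in[m]}$ of distinct vertices such that
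$(v_{1,a_1},\dots,v_{s,a_s})\in Y$ for all $a_1,\dots,a_s\in[m]$. Its rows are
called \emph{clusters}. As in~\cite{LS}, blow-ups are supplied by the
supersaturated form of a theorem of Erd\H{o}s.

\begin{theorem}[\cite{Erd,ES}]\label{thm:erdos}
Let $1/s,1/m,\gamma\gg\gamma'\gg1/n$. Every $Y\subseteq V^s$ with
$|Y|\geq\gamma n^s$ contains at least $\gamma'n^{sm}$ many $m$-blow-ups.
\end{theorem}

The next argument is taken from the proof of the Orientation Lemma
in~\cite{LS}.

\begin{lemma}\label{lem:seed}
Let $1/k,\eta\gg1/t\gg1/n$. Every $k$-graph $G$ with at least $\eta n^k$ edges
has a $t$-linked set.
\end{lemma}

\begin{proof}
Let $\eta\gg\gamma\gg\xi\gg1/t$. By Theorem~\ref{thm:erdos} with $m=2$, the
graph $B(G)$ has at least $\gamma n^{2k}$ edges. Szemer\'edi's Regularity
Lemma~\cite{Sze} gives a $\xi$-regular pair in $B(G)$ of density at least
$\gamma$, whose sides have the same size $h=\Omega(n^k)$. Delete the at most
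$\xi h$ nodes on each side that have fewer than $(\gamma-\xi)h$ neighbours on
the other side. Each remaining node keeps at least $\gamma h/2$ neighbours. By
regularity, two remaining nodes on opposite sides are joined by
$\Omega(n^{2k})$ walks of length $3$ through remaining nodes. Hence two nodes
on the same side are joined by $\Omega(n^{3k})$ such walks of length $4$. The
implied constants depend only on $\gamma$ and $\xi$.
\end{proof}

\begin{lemma}\label{lem:closure}
Let $1/k,1/t_0,\eta\gg1/t\gg1/n$. Every $t_0$-linked set $Z_0$ in a $k$-graph
$G$ lies in a $t$-linked set $Z$ such that at most $\eta n^{k+1}$ sets of size
$k+1$ contain both an edge of $\overline Z$ and an edge of $G\sm\overline Z$.
\end{lemma}

\begin{proof}
Let $\eta\gg\theta\gg1/t$. There is $p\leq1/\theta$ such that
$Z=\Gamma^p_{G,\theta}(Z_0)$ satisfies
$|\Gamma_{G,\theta}(Z)\sm Z|\leq\theta n^k$. Then at most $2\theta n^{2k}$
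edges of $B(G)$ leave $Z$. Lemma~\ref{lem:growth}(b), applied to the single set
$Z_0$ with parameter $t_0+\lceil1/\theta\rceil$, shows that $Z$ is $t$-linked.

Suppose that the conclusion fails. Then, for some $i\in[k]$, there are at least
$\eta n^{k+1}/k$ tuples $(z,v)$ such that $z\in Z$ and $z[i\to v]$ is an
ordered edge outside $Z$. By Theorem~\ref{thm:erdos}, these tuples contain at
least $3\theta n^{2k+2}$ many $2$-blow-ups. If $(z,v)$ and $(z',v')$ are the
columns of such a blow-up, then $z\in Z$ is adjacent to
$z'[i\to v']\notin Z$. Each adjacent pair arises from at most $n^2$ blow-ups.
So at least $3\theta n^{2k}$ edges leave $Z$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:decomposition}]
Let $\eta\gg1/t_0\gg1/t$. As long as at least $\eta n^k$ edges are uncoloured,
we apply Lemma~\ref{lem:seed} to them and obtain a $t_0$-linked set. We extend
it to a $t$-linked set $Z$ in $G$ by Lemma~\ref{lem:closure}, with
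$\eta/(k!\,t_0)$ in place of $\eta$. Then we give the uncoloured edges of
$\overline Z$ a new colour. Each round colours at least $n^k/(k!\,t_0)$ edges,
so there are at most $k!\,t_0$ rounds. All remaining $k$-sets receive
colour~$0$.

Properties (D1) and (D3) hold by construction. If two edges have different
colours, consider the first round in which one of them is coloured. The set
$\overline Z$ of this round contains exactly one of the two. Summing over the
rounds gives (D2).
\end{proof}

\section{Perfect matching allocation}\label{sec:allocation}

In this section, we prove Proposition~\ref{pro:allocation}. Fix a $t$-framework
$(Z,w)$ in $H$. Set $\alpha=\min\{1/t,\eps/(2k)\}$ and $m=k(t+1)$, and choose
\[ 1/k,1/t,\eps\gg\gamma\gg\zeta\gg\xi\gg1/h\gg1/n. \]

\subsection{Rooted blow-ups}
The \emph{list} $L(v)$ of a vertex $v$ is the set of $i\in[k]$ such that
$z[i\to v]$ is an ordered edge of $H$ for at least $\alpha n^k$ tuples
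$z\in Z$. A tuple $(v_1,\dots,v_k)$ of distinct vertices is \emph{admissible}
if $i\in L(v_i)$ for all $i$. A $k$-set is \emph{admissible} if it has an
admissible ordering. Let $E$ be the set of admissible edges of $H$.

If $z'$ is adjacent to $z$ in $B(H)$, then $z[i\to z'_i]$ is an ordered edge
for each $i$. So every node with at least $n^k/t$ neighbours in $Z$ is
admissible. In particular, all tuples of $Z$ are admissible, and $w$ is
supported on $E$ by (F3).

A \emph{block} is a sequence of $m$ pairwise disjoint members of $Z$. It
\emph{absorbs} a $k$-set $S$ if it avoids $S$ and its vertices together with
$S$ can be partitioned into edges of $H$.

\begin{lemma}[Rooted blow-ups]\label{lem:rooted}
Every admissible $k$-set $S$ is absorbed by at least $\gamma n^{km}$ blocks.
\end{lemma}

\begin{proof}
Let $(v_1,\dots,v_k)$ be an admissible ordering of $S$. Choose $z\in Z$. For
each $i\in[k]$, choose $z^{i,0}\in Z$ such that $z^{i,0}[i\to v_i]$ is an
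ordered edge, and a walk $z^{i,0},\dots,z^{i,\ell_i}=z$ in $B(H)[Z]$. By (F1)
and the pigeonhole principle, there are fixed lengths $1\leq\ell_i\leq t$ for
which this can be done in $\Omega(n^s)$ ways, where $s=k(1+\sum_i\ell_i)$. Here
the implied constants depend only on $k$, $t$ and $\eps$. We regard each
outcome as an $s$-tuple of vertices, and discard the $O(n^{s-1})$ tuples that
meet $S$. By Theorem~\ref{thm:erdos}, the rest contain $\Omega(n^{sk})$ many
$k$-blow-ups.

Fix one of these, and add $v_1,\dots,v_k$ as singleton clusters. From now on,
the entries of $z$ and $z^{i,p}$ denote clusters. Consider two lists of
$k$-tuples of clusters:
\begin{itemize}
\item the \emph{old} list consists of $z^{i,p}$ for $i\in[k]$ and
$0\leq p\leq\ell_i$;
\item the \emph{new} list consists of one copy of $z$, the tuples
$z^{i,0}[i\to v_i]$ for $i\in[k]$, and the tuples $z^{i,p}[i\to z^{i,p-1}_i]$
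for $i\in[k]$ and $1\leq p\leq\ell_i$.
\end{itemize}
Every transversal of an old tuple lies in $Z$, and every transversal of a new
tuple is an ordered edge of $H$. Identify each tuple with the formal sum of its
clusters. Then the new list minus the old list is
\[ z+\sum_{i=1}^k\Big(v_i-z^{i,0}_i
+\sum_{p=1}^{\ell_i}\big(z_i^{i,p-1}-z_i^{i,p}\big)\Big)
=z+\sum_{i=1}^k(v_i-z_i)=v_1+\dots+v_k. \]
The old list has $m'\leq m$ members and uses each cluster at most $k$ times. So
we can choose disjoint transversals of its members, at fixed positions of the
array. By the identity, their vertices together with $S$ can be rearranged into
transversals of the members of the new list.

Each resulting sequence of $m'$ tuples arises from at most $n^{sk-km'}$
blow-ups, so there are $\Omega(n^{km'})$ such sequences. Finally, we append
$m-m'$ members of $Z$ on new vertices, in $\Omega(n^{k(m-m')})$ ways.
\end{proof}

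\subsection{Perfect matchings}
We use the Weak Hypergraph Regularity Lemma~\cite{Chu} in the following form.
The set $E_0$ collects the edges that are not partite or lie in an irregular or
sparse tuple of parts.

\begin{lemma}\label{lem:regularity}
Let $1/k,\xi\gg1/h\gg1/n$. For every $k$-graph $E$, there are a partition of
$V$ into at most $h$ parts and a set $E_0\subseteq E$ of at most $\xi n^k$
edges with the following property. Every edge of $E\sm E_0$ meets $k$ distinct
parts $W_1,\dots,W_k$, and for all $U_i\subseteq W_i$ with $|U_i|\geq\xi|W_i|$,
some edge of $E$ meets each $U_i$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{pro:allocation}]
We assume that there is no $\eps$-barrier and construct a perfect matching.

\medskip\noindent\emph{Step 1: A perfect fractional matching.}
Apply Lemma~\ref{lem:regularity} to $E$. Let $X$ be the set of vertices in more
than $\sqrt\xi\,n^d$ edges of $E_0$, so $|X|\leq k\sqrt\xi\,n$. Let $E'$
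consist of the edges of $E$ that lie outside $E_0$ or meet $X$.

Fix $v\in V$, and consider the pairs $(z,i)$ with $z\in Z$ for which
$z[i\to v]$ is an ordered edge of $H\sm E'$. At most $k\alpha n^k$ of them have
$i\notin L(v)$. For the others, $z[i\to v]$ is admissible, so it is an ordered
edge of $E_0$ and $v\notin X$. There are at most $k!\sqrt\xi\,n^k$ such pairs.
In total, there are at most $\eps n^k$ pairs. Hence every $u$ that is
non-negative on all edges of $E'$ satisfies (B2), and therefore
$\langle b_w,u\rangle\geq0$.

By Farkas' lemma, there is $\omega'\colon E'\to[0,\infty)$ with
$\sum_{\sigma\ni v}\omega'(\sigma)=b_w(v)$ for all $v$. So
$\omega=\omega'+w/(2n^d)$ is a weighting of $E$ with total weight $1$ at each
vertex. Moreover,
\[ \omega(\sigma)\geq\frac1{2n^d}\ \text{ for }\sigma\in\overline Z,
\qquad\text{and}\qquad\omega(E_0)\leq|X|+\xi n. \]
We group the edges of $E$ into at most $h^k$ \emph{cells}, according to the
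number of vertices they have in each part. A matching $M\subseteq E$ is
\emph{feasible} if $|M\cap C|\leq\omega(C)$ for every cell $C$.

\medskip\noindent\emph{Step 2: Reserving blocks.}
Choose $K=\lfloor\zeta n\rfloor$ elements of $(V^k)^m$ independently and
uniformly at random. For a cell $C$, consider those of the $Km$ chosen
$k$-tuples that lie in $Z$ and are orderings of edges of $C$. Their expected
number is at most
\[ Km\,k!\,|\overline Z\cap C|/n^k\leq|\overline Z\cap C|/(2n^d)
\leq\omega(C). \]
By Chernoff's bound, with probability $1-o(1)$ their number is at most
$\omega(C)+n^{2/3}$ for every $C$. Similarly, by Lemma~\ref{lem:rooted}, with
probability $1-o(1)$ every admissible set is absorbed by at least $\gamma K/2$
chosen sequences. By Markov's inequality, with probability at least $1/2$ there
are at most $\zeta(km)^2K\leq\gamma K/8$ intersecting pairs of sequences.

Fix an outcome with these properties. Discard the sequences that are not blocks
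or meet another sequence. Then discard at most $\lceil n^{2/3}\rceil$ more for
each cell, so that the remaining blocks form a feasible matching $M_0$. Every
admissible set is absorbed by at least $\gamma K/5$ of these blocks.

\medskip\noindent\emph{Step 3: Covering most vertices.}
Let $M\supseteq M_0$ be a maximal feasible matching, and let $U$ be the set of
uncovered vertices. The \emph{slack} of a cell is $\omega(C)-|M\cap C|\geq0$.
The total slack is $|U|/k$, and the cells that use a part $W$ have total slack
at most $|U\cap W|$. Consider a cell that has slack at least $1$ and is not
contained in $E_0$. By maximality and Lemma~\ref{lem:regularity}, it uses a
part $W$ with $|U\cap W|<\xi|W|$. So such cells have total slack at most
$\xi n$. It follows that
\[ |U|\leq k\big(\xi n+h^k+\omega(E_0)\big)\leq2k^2\sqrt\xi\,n. \]

\medskip\noindent\emph{Step 4: Balancing the leftover.}
An \emph{assignment} is a map $\pi\colon V\to[k]$ with $\pi(v)\in L(v)$ for all
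$v$ that takes each value exactly $n/k$ times. Fix an admissible ordering of
each edge of $E$, and let each edge $\sigma$ send weight $\omega(\sigma)$ from
its $i$th vertex to $i$. Then each vertex sends weight $1$ to its list, and
each $i$ receives weight $n/k$. As $n/k$ is an integer, the integrality of
flows shows that an assignment exists.

Let $\pi_0(v)$ be the position of $v\in V\sm U$ in its edge of $M$. Choose an
assignment $\pi$ that agrees with $\pi_0$ on as many vertices as possible. Form
a multidigraph on $[k]$ with an arc from $\pi_0(v)$ to $\pi(v)$ for each vertex
$v$ where they differ. It has no directed cycle, since otherwise we could
restore $\pi_0$ along the cycle. At each $i$, the in-degree exceeds the
out-degree by at most $n/k-|M|=|U|/k$. So the arcs split into at most $|U|$
directed paths, and there are at most $k|U|$ arcs.

Delete from $M$ the at most $k|U|$ edges on which $\pi$ and $\pi_0$ differ. On
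the vertices that are now uncovered, $\pi$ takes each value equally often. So
these vertices split into at most $2k|U|$ admissible sets. At most $k|U|$
blocks of $M_0$ have lost an edge, and $3k|U|<\gamma K/5$. We can therefore
absorb the admissible sets into distinct intact blocks. This gives a perfect
matching of $H$.
\end{proof}

\section{Selecting a point}\label{sec:selection}

It remains to prove Proposition~\ref{pro:selection}. We label the sites with
random vertices. A degree argument shows that an odd number of simplices are
labelled with an edge that surrounds them. We then move the labels into the
sets $A(y,a)$, one site at a time and for each colour separately, and check
that the parity is preserved.

We use the Local Lemma of Erd\H{o}s and Lov\'asz~\cite{EL}. It states that
finitely many events can be avoided simultaneously if each has probability at
most $1/(4D)$ and is mutually independent of all but at most $D$ of the others.

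\begin{proof}[Proof of Proposition~\ref{pro:selection}]
Suppose that (S1) and (S2) fail for all $d$-simplices. For each $d$-simplex
$\tau$, fix one of its sites $y_0$, and write $H_\tau=H_{y_0}$ and
$T_\tau=T_{y_0}$.

\medskip\noindent\emph{Step 1: Random labels.}
For each site $y$, choose a \emph{label} $\phi(y,\ast)\in V$, and a label
$\phi(y,a)\in A(y,a)$ for each colour $a$ of $\chi_y$. All choices are uniform
and independent. So a label takes a given value with probability at most
$\kappa/n$, where $\kappa=4d+1$.

A \emph{pattern} $a$ on a simplex of $\cT$ assigns to each of its sites $y$ a
colour $a(y)$ of $\chi_y$ or the symbol $\ast$. We write $\phi(a)$ for the set
of the labels $\phi(y,a(y))$. A $k$-set $\sigma$ \emph{fits} $a$ if
$\chi_y(\sigma)=a(y)$ whenever $a(y)\neq\ast$. Call a $d$-simplex $\tau$
\emph{bad} if one of the following occurs.
\begin{enumerate}[(E1)]
\item Two labels at the sites of $\tau$ coincide, or one of them lies in
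$T_\tau$.
\item For some pattern $a$ on $\tau$ and site $z\in\tau$ with $a(z)\neq\ast$,
the set $\phi(a)+\phi(z,\ast)$ contains an edge of $H_\tau$ that fits $a$ and
one that does not.
\item For some pattern $a$ on $\tau$ without $\ast$, the set $\phi(a)$ is an
edge of $H_\tau$ that fits $a$.
\end{enumerate}
The probability of (E1) is $O_{d,q}(1/n)$. For (E2), we choose $z$, the sites
with symbol $\ast$, an ordered $(k+1)$-set counted in (S1), and the edge in it
that fits. These choices determine $a$. So (E2) has probability at most
\[ k\cdot2^k\cdot(k+1)!\,\eta n^{k+1}\cdot(k+1)\cdot(\kappa/n)^{k+1}
=O_d(\eta). \]
Likewise, the edge in (E3) is counted in (S2) and determines $a$. So (E3) has
probability at most $k!\,\eta\kappa^k$. Note that the last two bounds do not
depend on $q$. Each $d$-simplex shares a site with at most $3^dd!$ others. By
the Local Lemma, we can fix labels for which no simplex is bad.

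For a set $Y$ of sites, a pattern has \emph{type} $Y$ if it assigns $\ast$
precisely to those of its sites that lie outside $Y$. Let $s(Y)$ be the number
of pairs $(\tau,a)$, where $a$ is a pattern of type $Y$ on a $d$-simplex $\tau$
and $\phi(a)$ is an edge of $H_\tau$ that fits $a$. As (E3) never occurs,
$s(Y)=0$ when $Y$ contains all sites. We obtain a contradiction by showing that
$s(Y)$ is always odd.

\medskip\noindent\emph{Step 2: The number $s(\varnothing)$ is odd.}
Let $g\colon Q\to\Delta$ be affine on the simplices of $\cT$, with
$g(y)=\phi(y,\ast)$ at each site. Set $\Phi(x)=f(g(x))-x$. Since $f(\Delta)$
lies in the interior of $Q$, the map $\Phi|_{\partial Q}$ is linearly homotopic
in $\R^d\sm\{0\}$ to $x\mapsto x_0-x$, where $x_0$ is the centre of $Q$. So it
has winding number $1$ around $0$.

Let $\tau$ be a $d$-simplex with chosen site $y_0$. As (E1) does not occur,
$\sigma=g(\tau)$ is a $k$-set that avoids $T_\tau$. Hence $f(\partial\sigma)$
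is disjoint from $\tau$, and $\Phi|_{\partial\tau}$ is linearly homotopic in
$\R^d\sm\{0\}$ to $x\mapsto f(g(x))-y_0$. So $\Phi|_{\partial\tau}$ has winding
number $1$ if and only if $\sigma\in H_\tau$. The boundaries $\partial\tau$ sum
to $\partial Q$ modulo $2$, and so $s(\varnothing)$ is odd.

\medskip\noindent\emph{Step 3: Adding a site preserves the parity.}
Let $z\notin Y$ be a site. Consider a $d$-simplex $\tau\ni z$ and a pattern $a$
of type $Y+z$ on $\tau$. The $(k+1)$-set $S=\phi(a)+\phi(z,\ast)$ avoids
$T_\tau$, so it contains an even number of edges of $H_\tau$ by (H2). As (E2)
does not occur, all or none of them fit $a$. Let $[\sigma]$ be $1$ if $\sigma$
is an edge of $H_\tau$ that fits $a$, and $0$ otherwise. Then
\[ [S-\phi(z,\ast)]+[S-\phi(z,a(z))]+\sum_{y\in\tau-z}[S-\phi(y,a(y))]
\equiv0\pmod2, \]
where $y$ ranges over sites. We sum this over all such $\tau$ and $a$.

The first terms give the contribution of the simplices containing $z$ to
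$s(Y+z)$. The set in the second term does not depend on $a(z)$, and it has
exactly one colour under $\chi_z$. So the second terms give the contribution of
these simplices to $s(Y)$. All other simplices contribute equally to $s(Y)$ and
$s(Y+z)$.

For the remaining terms, fix $\tau$ and $y$, and let $\rho=\tau-y$. The set
$S-\phi(y,a(y))$ depends only on the restriction $a'$ of $a$ to $\rho$. It
avoids $T_\tau$, so by~\eqref{eq:tame} it lies in $H_\tau$ if and only if it
lies in $H_z$. Summing over $a(y)$ removes the condition on its colour under
$\chi_y$, if there is one. So the terms for $\tau$ and $y$ add up to the number
of patterns $a'$ of type $Y+z$ on $\rho$ for which $\phi(a')+\phi(z,\ast)$ is
an edge of $H_z$ that fits $a'$. This number depends on $\rho$ but not on
$\tau$. If $\rho\not\subseteq\partial Q$, then $\rho$ lies in two
$d$-simplices, and the number is counted twice. If $\rho\subseteq\partial Q$,
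then $z\notin f(\Delta)$, so $H_z$ is empty and the number is zero. Hence
$s(Y+z)\equiv s(Y)\pmod2$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have proved the continuous version of Birch's theorem in every dimension for
all large $r$. Three questions remain.

\subsection{Few parts}
Our $r_0$ comes from regularity lemmas and is very large. The method needs
dense hypergraphs of fixed uniformity. It says nothing about
Conjecture~\ref{con:birch} when $d$ is large compared to $r$, which is the
range of the counterexamples in~\cite{AKS,AMSW,BFZ}.

\subsection{The last $d$ vertices}
Corollary~\ref{cor:tverberg} leaves $d+1$ possible values for $N_r(d)$. With
fewer than $(d+1)r$ vertices, some faces must have dimension below $d$. Our
argument discards such faces through the sets $T_x$, so a further idea is
needed to determine the value.

\subsection{Colours}
Corollary~\ref{cor:graph} gives rainbow partitions for colourings whose classes
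have size at most $\mu r$. The problem of B\'ar\'any and Larman~\cite{BL}
concerns $d+1$ classes of size $r$. Its topological version holds when $r+1$ is
prime~\cite{BMZ} or $r$ is prime~\cite{Sob2}. Does it hold, at least for affine
maps, when $d$ is fixed and $r$ is large? The rainbow edges of $H_x$ need not
satisfy (H2) or (H3), and our proof relies on both.

\end{document}
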